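\documentclass[prl,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Bose-Einstein condensation with long range hopping in the Bose-Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state of the Bose-Hubbard model with hopping $J/r^s$ in $d$ dimensions, without the mean-field approximation. For $d<s<3d$ we prove an infrared bound on the one-body density matrix that holds at every filling and every repulsion. It implies that the one dimensional lattice has a true condensate for all $1<s<3$, at any filling, when the repulsion is weak enough. This includes the range $2<s<3$, where recent Monte Carlo data were interpreted as quasi-long-range order. At any repulsion, including the hard-core limit, the bound excludes an algebraic decay with exponent below $(3-s)/2$. Finally, we prove that the condensate density tends to its mean-field value as $s$ decreases to $d$, in every dimension.
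\end{abstract}

\maketitle

\section{I. Introduction}

The observation of the superfluid-Mott transition in an optical lattice \cite{Greiner} made lattice bosons a testing ground for quantum many-body theory. Rydberg arrays and ion chains now realize couplings that decay as a power of the distance, and both have shown signatures of a broken continuous symmetry \cite{Chen,Feng}.

The simplest model with such couplings and a Mott phase is the Bose-Hubbard Hamiltonian
\begin{equation}\label{eq:H}
H=-\sum_{x\neq y}J_{xy}b_x^\dagger b_y+\frac U2\sum_x n_x(n_x-1),
\end{equation}
with $J_{xy}=J/|x-y|^s$ and $J,U>0$. Ferraretto and Salasnich \cite{FS} treated it in mean-field theory. For $s$ slightly above $d$ they found a condensate when
\begin{equation}\label{eq:c2}
c_2=\frac{s-d}{J\Omega_d}-\frac{\bar n}{\mu-U(\bar n-1)}-\frac{\bar n+1}{U\bar n-\mu}
\end{equation}
is negative. Here $\Omega_d$ is the solid angle, $\mu>0$ is the chemical potential and $\bar n=\lceil\mu/U\rceil$. Their theory neglects the fluctuations of the order parameter, and they noted that it is unreliable for $d=1$.

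Later studies of the chain disagree on whether the condensate survives. Renormalization group arguments predict an ordered phase for $s<3$ \cite{MGG,Orignac}. Large scale Monte Carlo simulations instead report true order only for $s\le2$, and an anomalous quasi-long-range order for $2<s\le3$ \cite{GPP}.

The rigorous results known to us do not decide the question. Reflection positivity gives order for half-filled hard-core bosons \cite{KLS} and for long range antiferromagnetic chains of large spin \cite{PBP}, but it is not available for Eq.~(\ref{eq:H}). Condensation is known on the complete graph \cite{BD}, and a proof for the dilute three dimensional hard-sphere gas has recently appeared \cite{OAI}. The mean-field energy is exact at infinite coordination number \cite{FPP}, and its minimizer is unique \cite{FLPP}. Convergence of the energy, however, does not imply long range order.

Here we prove that the condensate exists in the whole range $d<s<3d$, which for the chain is $1<s<3$. The main results are the infrared bounds (\ref{eq:IR1}) and (\ref{eq:IR2}), the bound (\ref{eq:1d}) on the condensate fraction of the chain, and the limit (\ref{eq:MF}), which justifies Eq.~(\ref{eq:c2}). We double the size of a block repeatedly, in the spirit of Dyson's work on long range ferromagnets \cite{Dyson}. The coherence lost at each step is controlled by the current between the two halves, and this current is controlled by diamagnetism \cite{Simon}.

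\section{II. Ground state correlation inequalities}

We take $N\ge1$ bosons on a periodic hypercubic lattice of unit spacing and side $M$, a power of two. Distances are Euclidean distances on the torus. We write $V=M^d$, $\rho=N/V$ and $J_0=\sum_yJ_{xy}$, with $J_{xx}=0$.

By the Perron-Frobenius theorem the ground state $\Psi$ is unique and positive in the occupation basis. It is therefore invariant under translations and inversions. The condensate density is
\begin{equation}
\rho_0=V^{-2}\sum_{x,y}\langle b_x^\dagger b_y\rangle .
\end{equation}
For a real function $f$ let $b(f)=\sum_xf_xb_x$, and define
\begin{align}
G(f,g)&=\langle b^\dagger(f)b(g)\rangle,\nonumber\\
T(f,f';g,g')&=\langle b^\dagger(f)b^\dagger(f')b(g)b(g')\rangle,\\
G(f)&=G(f,f),\qquad R(f)=\|b(f)^2\Psi\|.\nonumber
\end{align}
An argument $x$ stands for the indicator of the site $x$. The kernels of $G$ and $T$ are nonnegative, so both increase with nonnegative arguments. Since $G(f)^2\le\langle[b^\dagger(f)b(f)]^2\rangle=R(f)^2+\|f\|^2G(f)$, where $\|f\|^2=\sum_xf_x^2$, we have
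\begin{equation}\label{eq:GR}
G(f)\le R(f)+\|f\|^2 .
\end{equation}

Further inequalities come from a Lee-Yang property. We represent states by polynomials, with $b_x^\dagger=z_x$ and $b_x=\partial_x$. A polynomial is called \emph{stable} if it does not vanish when all its variables have positive real part. We use two known facts.

(i) A limit of stable polynomials of bounded degree is stable or zero (Hurwitz). In particular, setting some variables to zero gives a stable or zero polynomial.

(ii) Let $Q(\xi,v)$ be stable. Replacing each $\xi_x$ by $\partial/\partial v_x$, placed to the left, gives a stable or zero polynomial (Ref.~\cite{LS}, Proposition 2.2).

We first show that $\Psi$ is stable, adapting an idea used for the exclusion process in Ref.~\cite{BBL}. In imaginary time the hopping acts as $P(z)\mapsto P(e^{\tau\mathsf J}z)$, where $\mathsf J=(J_{xy})$. This preserves stability because $e^{\tau\mathsf J}$ has positive entries.

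For the interaction, factorize a stable $P$ in the variable $z_x$. This shows that $\mathrm{Re}(\partial_xP/P)\ge0$ when all variables have positive real part. Hence
\[
(1+\alpha n_x)P=z_xP\,(1/z_x+\alpha\,\partial_xP/P)
\]
is stable for $\alpha>0$. With $\alpha=\sqrt{\tau U/m}$ and $m\to\infty$,
\[
e^{-m\alpha N}\prod_x(1+\alpha n_x)^m\to e^{-\tau U\sum_xn_x^2/2}.
\]
So the interaction also preserves stability at fixed $N$, and by Trotter's formula $e^{-\tau H}$ does. Applying it to $(\sum_xz_x)^N$, normalizing and letting $\tau\to\infty$ proves the claim.

By (ii), the generating function
\[
Z(u,v)=\langle e^{b^\dagger(u)}e^{b(v)}\rangle=\Psi(u+\partial_v)\Psi(v)
\]
is stable too, since $Z(0,0)=1$. This has two consequences for $f,g,g'\ge0$.

First, $Z(\alpha f,\beta g)$ depends only on the product $\alpha\beta$, which takes every value outside $(-\infty,0]$ when $\alpha$ and $\beta$ have positive real part. It thus equals $\prod_j(1+\lambda_j\alpha\beta)$ with $\lambda_j>0$. Its expansion gives $\sum_j\lambda_j=G(f,g)$ and $\sum_{i<j}\lambda_i\lambda_j=T(f,f;g,g)/4$. As in Newman's inequalities \cite{Newman}, it follows that
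\begin{equation}\label{eq:Gauss}
T(f,f;g,g)\le2G(f,g)^2 .
\end{equation}

Second, apply $(f\cdot\partial_u)^2$ to $Z$ and set $u=0$, $v=\alpha g+\beta g'$. The result $T(f,f;v,v)/2$ is a stable or zero quadratic form in $(\alpha,\beta)$. Its roots in $\alpha/\beta$ are real, which gives a reversed Schwarz inequality of the kind familiar for Lorentzian polynomials \cite{BH}:
\begin{equation}\label{eq:rev}
T(f,f;g,g')^2\ge T(f,f;g,g)\,T(f,f;g',g').
\end{equation}

Now let $f_1=f$ and $f_2$ be nonnegative functions exchanged by a lattice inversion. By symmetry, $T$ takes only four values on them:
\begin{align*}
p&=T(f_1,f_1;f_1,f_1),& q&=T(f_1,f_1;f_1,f_2),\\
r&=T(f_1,f_1;f_2,f_2),& t&=T(f_1,f_2;f_1,f_2).
\end{align*}
The ordinary Schwarz inequality gives $p\ge r$. Use Eq.~(\ref{eq:rev}) with $g=f_1$ and $g'=f_2$. Taking $f_1$ in the first two slots gives $q^2\ge pr$, so $q\ge r$. Taking $f_1+f_2$ there gives $2q+2t\ge p+2q+r$. Therefore
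\begin{equation}\label{eq:Delta}
0\le p-r\le2\Delta,\qquad \Delta\equiv t-r .
\end{equation}

Put $F=(f_1+f_2)/2$ and $h=(f_1-f_2)/2$. Then
\begin{align*}
16R(F)^2&=2p+8q+2r+4t\ge16r,\\
16R(h)^2&=2p-8q+2r+4t\le8\Delta .
\end{align*}
We also have $G(f)-G(F)=G(h)$. With Eqs.~(\ref{eq:GR}) and (\ref{eq:Delta}) we obtain
\begin{align}
R(F)^2&\ge R(f)^2-2\Delta,\label{eq:step1}\\
G(f)-G(F)&\le\sqrt{\Delta/2}+\|f\|^2 .\label{eq:step2}
\end{align}
The single number $\Delta$ thus controls the coherence lost in averaging $f_1$ with $f_2$.

\section{III. Infrared bound with long range hopping}

From now on $d<s<3d$, and $C,c$ are positive constants that depend only on $d$ unless stated otherwise. Lengths $L$ are powers of two.

For $L\le M$ let $\chi_L$ be the uniform probability on a cube of side $L$, and let $\phi_L=\chi_L*\chi_L$ be its convolution with itself. We study
\begin{equation}\label{eq:rhoL}
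\rho_L=G(\phi_L)=\frac1V\sum_k|\hat\chi_L(k)|^4\,n_k ,
\end{equation}
where $n_k$ is the momentum distribution. This is an average of $\langle b_x^\dagger b_y\rangle$ over distances of order $L$. It satisfies $\rho_1=\rho$ and $\rho_L\ge\rho_M=\rho_0$.

The errors will be measured by
\begin{gather}
\delta_L=\sqrt{\frac{W_L+U\rho}{J}}\;L^{-\theta},\qquad\theta=\frac{3d-s}{2},\label{eq:delta}\\
W_L=\sum_{x\in\mathbb Z^d\setminus0}\frac{J}{|x|^s}\min\Big(1,\frac{|x|^2}{L^2}\Big).\nonumber
\end{gather}
The energy $W_L$ decreases with $L$ and is at least $cJL^{d-s}$. Hence $\delta_{2L}\le2^{-\theta}\delta_L$ and $\delta_L\ge cL^{-d}$.

For $L\le M/2$ we pass from $\phi_L$ to $\phi_{2L}$ in $2d$ steps. Each step averages the current function $f_1=f$ with its translate $f_2$ by $L$ along an axis, and each axis is used twice. Every such $f$ has a center of symmetry, so an inversion exchanges $f_1$ and $f_2$. Moreover
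\begin{equation}\label{eq:f}
f\le L^{-d},\quad|\hat f|\le|\hat\chi_L|^2,\quad G(\chi_L)\le CG(f).
\end{equation}
The last bound holds because $f\ge4^{-d}\phi_L$, and $\phi_L$ is at least $2^{-d}$ times a translate of $\chi_L$.

To estimate $\Delta$ we introduce the anti-Hermitian current
\[
X=b^\dagger(f_1)b(f_2)-b^\dagger(f_2)b(f_1)=\sum_{x,y}\kappa_{xy}b_x^\dagger b_y .
\]
The matrix $\kappa=f_1f_2^{\mathsf T}-f_2f_1^{\mathsf T}$ obeys
\begin{gather}
|\kappa_{xy}|\le\min(L^{-2d},4F_xF_y),\nonumber\\
|(\kappa^2)_{xy}|\le16L^{-d}F_xF_y.\label{eq:kappa}
\end{gather}
Normal ordering gives $\|X\Psi\|^2=2\Delta+\langle b^\dagger\kappa^{\mathsf T}\kappa b\rangle$, and the last term is nonnegative. Since $\Psi$ is real, $X\Psi$ is orthogonal to it. As in Ref.~\cite{KLS}, the Schwarz inequality then gives
\begin{gather}
2\Delta\le\|X\Psi\|^2\le\sqrt{m_{-1}m_1},\label{eq:CS}\\
m_{\pm1}=\langle X\Psi,(H-E)^{\pm1}X\Psi\rangle,\nonumber
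\end{gather}
where $E$ is the ground state energy.

We bound $m_{-1}$ by diamagnetism. Multiply $J_{xy}$ by the phase $\exp(i\alpha\kappa_{xy}/J_{xy})$. The new ground state energy is at least $E$, as one sees by replacing the amplitudes of any state by their moduli. Its first order shift vanishes, and its second order shift is
\[
\alpha^2\Big[\frac12\sum_{x\ne y}\frac{\kappa_{xy}^2}{J_{xy}}G(x,y)-m_{-1}\Big].
\]
The bracket must therefore be nonnegative. On the support of $F$ we have $J_{xy}\ge cJL^{-s}$ for $x\ne y$. With Eq.~(\ref{eq:kappa}) and $G(F)\le G(f)$ this gives
\begin{equation}\label{eq:m-1}
m_{-1}\le CJ^{-1}L^{s-2d}\,G(f).
\end{equation}

The moment $m_1$ is the coefficient of $\alpha^2$ in $\langle e^{-\alpha X}He^{\alpha X}\rangle$. This rotation replaces $b$ by $e^{\alpha\kappa}b$. We treat the two parts of $H$ in turn.

Up to a constant the hopping is $b^\dagger\epsilon b$, where $\epsilon=J_0-\mathsf J$ has eigenvalues $\epsilon_k=\sum_xJ_{0x}(1-\cos k\cdot x)$. It contributes
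\[
\langle b^\dagger[\kappa^{\mathsf T}\epsilon\kappa+\tfrac12(\epsilon\kappa^2+\kappa^2\epsilon)]b\rangle .
\]
This is a sum of eight terms of the forms $\pm(f_i\cdot\epsilon f_j)\,G(f_l,f_m)$ and $\pm(f_i\cdot f_j)\,G(\epsilon f_l,f_m)$. Since $|\hat\chi_L|^2\le\min(1,C/L^2|k|^2)$, we have $\epsilon_k|\hat\chi_L|^2\le CW_L$. Evaluating the terms in momentum space with Eq.~(\ref{eq:f}), we find
\begin{align*}
|f_i\cdot\epsilon f_j|&\le CW_L\|\chi_L\|^2=CW_LL^{-d},\\
|G(\epsilon f_l,f_m)|&\le CW_LG(\chi_L)\le CW_LG(f).
\end{align*}
Also $f_i\cdot f_j\le L^{-d}$ and $G(f_l,f_m)\le G(f)$. The hopping thus contributes at most $CW_LL^{-d}G(f)$.

The interaction contributes
\[
U\sum_x\Big[2\|b_x(\kappa b)_x\Psi\|^2+\big\langle b_x^{\dagger2}\big((\kappa b)_x^2+b_x(\kappa^2b)_x\big)\big\rangle\Big].
\]
By Eq.~(\ref{eq:kappa}) and the positivity of $T$, the bracket is at most $C$ times
\[
F_x^2\,[T(x,F;x,F)+T(x,x;F,F)]+L^{-d}F_xT(x,x;x,F).
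\]
Equation~(\ref{eq:Gauss}) bounds all three terms:
\begin{align*}
T(x,x;F,F)&\le2G(x,F)^2\le2\rho\,G(F),\\
T(x,F;x,F)&\le8\rho\,G(F),\\
T(x,x;x,F)&\le4\rho\,G(x,F).
\end{align*}
For the second line take both functions in Eq.~(\ref{eq:Gauss}) equal to $1_x/\sqrt\rho+F/\sqrt{G(F)}$. For the third take $1_x$ and $1_x/\rho+F/G(x,F)$. In each case keep only the desired terms on the left. Summing over $x$, with $F\le L^{-d}$ and $\sum_xF_x=1$, and adding the hopping, we obtain
\begin{equation}\label{eq:m1}
m_1\le C(W_L+U\rho)L^{-d}G(f).
\end{equation}

Equations (\ref{eq:CS})--(\ref{eq:m1}) give $\Delta\le C\delta_LG(f)$. We will only need the weaker form
\begin{equation}\label{eq:key}
\Delta\le C\delta_L\,[G(f)+L^{-d}].
\end{equation}

We now insert this in Eqs.~(\ref{eq:step1}) and (\ref{eq:step2}). If $R(f)\ge L^{-d}$, Eq.~(\ref{eq:GR}) gives $\Delta\le C\delta_LR(f)$, and so
\[
R(f)-R(F)\le2\Delta/R(f)\le C\delta_L .
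\]
If $R(f)<L^{-d}$, the bound $R(f)-R(F)\le C\delta_L$ is immediate. Likewise $G(f)-G(F)$ is at most $C(\sqrt{\rho\delta_L}+\delta_L)$. It is also at most $\rho$, and hence at most $C\sqrt{\rho\delta_L}$.

It remains to add these losses from scale $L$ to scale $M$. At the last scale $\phi_M=1/V$, and Eq.~(\ref{eq:Gauss}) gives $R(\phi_M)\le\sqrt2\rho_0$. The zero momentum mode holds at most $N$ bosons, so also $R(\phi_M)^2\le\rho\rho_0$. Using Eq.~(\ref{eq:GR}) at the first scale, we reach our main result.

\emph{For $d<s<3d$, all $J,U,N$ and all $L\le M$,}
\begin{gather}
\rho_L\le\min\big(\sqrt2\,\rho_0,\sqrt{\rho\rho_0}\big)+CD_L,\label{eq:IR1}\\
0\le\rho_L-\rho_0\le C\theta^{-1}\sqrt{\rho\,\delta_L},\label{eq:IR2}
\end{gather}
\emph{where $D_L=\sum_{j\ge0}\delta_{2^jL}\le C\delta_L/\theta$.}

The errors do not depend on the lattice size. Coherence above $CD_L$ at one finite scale therefore forces a condensate in the thermodynamic limit. For $s<d+2$, Bogoliubov theory predicts $\rho_L-\rho_0\propto\sqrt{U\rho/J}\,L^{-\theta}$ at large $L$, which is the form of the error in Eq.~(\ref{eq:IR1}).

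If $M$ is not a power of two, the iteration stops at a scale $L'>M/2$, where $\phi_{L'}\le2^d/V$. Equation~(\ref{eq:IR1}) then holds with the minimum multiplied by $4^d$, which still forces a condensate.

\section{IV. Condensation in the one dimensional lattice}

At weak coupling the energy supplies the coherence needed to start the iteration. Take as a trial state the one with all bosons at zero momentum. Since the interaction is nonnegative, we get
\[
\sum_xJ_{0x}\,[\rho-G(0,x)]\le U\rho^2/2 .
\]
Every term on the left is nonnegative. Using $\phi_L\le L^{-d}$ and $J_{xy}\ge cJL^{-s}$ on its support, we find $\rho-\rho_L\le C(U\rho^2/J)L^{s-d}$. With $\sqrt{\rho\rho_0}\le(\rho+\rho_0)/2$, Eq.~(\ref{eq:IR1}) gives
\begin{equation}\label{eq:depl}
\rho-\rho_0\le C\Big[\frac{U\rho^2}{J}L^{s-d}+D_L\Big].
\end{equation}
The first term can be dropped for $L=1$. The inequality also holds for $L>M$, because $\rho_M=\rho_0$. Taking first $L$ large and then $U$ small, we see that $\rho_0/\rho\to1$ as $U/J\to0$ at fixed $\rho$, uniformly in $M$, for all $d<s<3d$.

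For $d=1$ we make this quantitative. Let $C_s$ denote constants that depend on $s$. Then $W_L\le C_sJL^{1-s}$, and so
\[
D_L\le C_s\big[L^{-1}+\sqrt{U\rho/J}\;L^{(s-3)/2}\big].
\]
Put $g=U\rho^2/J$. If $g\le1$, choose $L$ within a factor two of $g^{-1/s}$. Equation~(\ref{eq:depl}) then bounds $1-\rho_0/\rho$ by $C_s[(\rho L)^{-1}+(\rho L)^{-3/2}]$. Since $1-\rho_0/\rho\le1$, it is at most $C_sg^{1/s}/\rho$. If $g>1$, the choice $L=1$ gives the bound $C_s(1/\rho+\sqrt{U/J\rho})$.

In both cases $1-\rho_0/\rho\le C_sg^{1/3}/\rho$. For $\rho\le1$ and $g>1$, the bound $g^{1/s}/\rho$ holds trivially. We conclude that, \emph{for $1<s<3$ and uniformly in the length of the chain,}
\begin{equation}\label{eq:1d}
1-\frac{\rho_0}{\rho}\le C_s
\begin{cases}
(U\rho^{2-s}/J)^{1/s}&\text{if }\rho\le1,\\
(U/J\rho)^{1/3}&\text{if }\rho\ge1.
\end{cases}
\end{equation}
The chain thus has a condensed phase at every filling. In particular, the $\bar n$-th Mott lobe cannot extend beyond $J/U=C_s/\bar n$.

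The guaranteed range of couplings closes only as a power when $s\to3$. For $2\le s<3$ we have $W_L\le CJL^{1-s}\log2L$. At unit filling this gives
\[
D_L\le C\Big[\frac{\sqrt{\log2L}}{L}+\frac{\sqrt{U/J}}{3-s}\Big].
\]
Fixing $L$ large in Eq.~(\ref{eq:depl}), we find $\rho_0\ge1/2$ whenever $U/J\le c\,(3-s)^2$.

It follows that the quasi-long-range order reported for $2<s<3$ in Ref.~\cite{GPP} cannot describe the whole superfluid phase. Equation~(\ref{eq:IR1}) also restricts it at strong coupling. If $\rho_0\to0$ in the thermodynamic limit, then $\rho_L=O(L^{-(3-s)/2})$. Hence, \emph{at any coupling, an asymptotic decay $\langle b_0^\dagger b_x\rangle\sim|x|^{-\gamma}$ with $0<\gamma<(3-s)/2$ is impossible.}

For $s\ge3$ the argument of Pitaevskii and Stringari \cite{PS} excludes a condensate, provided the static density response is bounded at small momentum. Under that hypothesis, which we neither prove nor use, the range $s<3$ is optimal.

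\section{V. Long range hopping with a hard core}

The largest simulations of Ref.~\cite{GPP} concern hard-core bosons, for which Eq.~(\ref{eq:delta}) is infinite. We now extend the infrared bound to this case, with $N\le V$.

The hard-core ground state is the limit of $\Psi$ as $U\to\infty$, so the results of Sec.~II still hold. We iterate with $\chi_L$ in place of $\phi_L$, using each axis once per doubling. Then $f_1$ and $f_2$ have disjoint supports.

In this section $b_x$ is the hard-core operator, with $[b_x,b_x^\dagger]=1-2n_x$. This does not change $G$ or $T$. Put $w=L^{-d}$ and $a^2=G(f)+w$. Normal ordering now gives
\[
\|X\Psi\|^2\ge2\Delta-2wG(f),
\]
and Eq.~(\ref{eq:m-1}) is unchanged. We only need a new bound on $m_1=\frac12\langle[X,[X,H]]\rangle$.

Let $Y,Y',Y''$ denote any of $b(f_i)$ and $b^\dagger(f_i)$, and let $H_j$ denote any $j$-fold commutator of $H$ with such operators. We have $\|Y\|\le1$, $\|Y\Psi\|\le a$ and $\|[Y,Y']\|\le w$. For $1\le j\le3$ we also have
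\[
\|H_j\|\le CJ_0w^{j-1},\qquad\|H_1\Psi\|\le J_0a .
\]
For the first bound, a commutator leaves a bond term on its two sites and multiplies its norm by at most $Cw$. Only bonds touching the supports survive. For the second, the matrix elements of $H_1$ are dominated in modulus by those of $b(\mathsf Jf_i)$ or its adjoint, and $\mathsf Jf_i/J_0$ is an average of translates of $f$.

By the Leibniz rule, $[X,[X,H]]$ is a sum of a bounded number of products. Up to the order of the factors, each is $YH_2Y'$ or $Y[Y',Y'']H_1$. In these orders the expectation is at most $CJ_0wa^2$ in modulus. Exchanging two adjacent factors adds an operator of norm at most $CJ_0w^2$. This follows from the bounds above and the fact that $[Y',Y'']$ is zero or $\pm\sum_x(f_i)_x^2(1-2n_x)$.

Hence $m_1\le CJ_0wa^2$, and Eq.~(\ref{eq:key}) holds with
\begin{equation}\label{eq:hc}
\delta_L=\sqrt{W_1/J}\;L^{-\theta},
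\end{equation}
where we used $J_0\le W_1$. The iteration proceeds as before, and $\rho_L\le G(\chi_L)$. Thus \emph{Eqs.~(\ref{eq:IR1}) and (\ref{eq:IR2}) hold for hard-core bosons at every filling, with $\delta_L$ given by Eq.~(\ref{eq:hc}).} So does the restriction on $\gamma$ found in Sec.~IV.

\section{VI. Exactness of mean-field theory for $s\to d$}

We return to finite $U$ and to Eq.~(\ref{eq:c2}). Fix $\mu$, $U$ and $K>0$, and set
\[
J=K\sigma/\Omega_d,\qquad\sigma=s-d\le1/2 .
\]
Then $J_0\to K+O(\sigma)$ as $M\to\infty$. Let $N$ minimize $E-\mu N$. Comparison with the vacuum bounds $\rho$ uniformly in $M$ and $\sigma$. In this section constants may also depend on $\mu$, $U$ and $K$.

With $H_{\rm loc}=Un(n-1)/2-\mu n$, the mean-field energy is a minimum over one-site states,
\[
e(K)=\min_\varphi\big[\langle H_{\rm loc}\rangle_\varphi-K|\langle b\rangle_\varphi|^2\big].
\]
We use two results about it. Both sources shift the chemical potential by the hopping energy.

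(a) On $z$-regular graphs with hopping $K/z$, the lowest eigenvalue of $H-\mu N$ per site tends to $e(K)$ as $z\to\infty$ (Ref.~\cite{FPP}, Theorem 2).

(b) The minimizer is unique up to phases. For $\mu/U$ positive and not an integer, its order parameter $\psi=\langle b\rangle_\varphi$ is nonzero exactly when $c_2<0$ (Ref.~\cite{FLPP}, Theorem 1). By uniqueness, the concave function $e$ is differentiable, with $e'(K)=-|\psi|^2$.

The exact energy per site is
\begin{equation}\label{eq:split}
\langle H_{\rm loc}\rangle-J_0\rho_0-S,\qquad S=\frac1V\sum_{k\ne0}J_kn_k,
\end{equation}
where $J_k$ is the Fourier transform of the hopping. We show that the infrared bound makes $S$ small.

For $k\neq0$ let $\ell=\pi/\max_i|k_i|$, and split the hopping at distance $\ell$. The inner part has sum at most $CJ\log2\ell$. The outer part has total variation at most $CJ/\ell$ along any axis. Summation by parts along the axis of the largest $|k_i|$ bounds its transform by $CJ$.

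Thus $|J_k|$ is at most $CJ$ times the number of powers of two with $1\le L\le\ell$. For each of these, $|\hat\chi_L(k)|\ge(2/\pi)^d$. Here $\delta_L\le C\sigma^{-1/2}L^{-d/2}$, so Eqs.~(\ref{eq:rhoL}) and (\ref{eq:IR2}) give
\begin{align}
|S|&\le CJ\sum_{L\le M}(\rho_L-\rho_0)\nonumber\\
&\le C\sigma\sum_{j\ge0}\min\big(1,\sigma^{-1/4}2^{-jd/4}\big)\le C\sigma\log\frac1\sigma ,
\end{align}
uniformly in $M$.

A product trial state shows that the energy (\ref{eq:split}) is at most $e(J_0)$. Conversely, use $\Psi$ as a trial state on the complete graph with $V$ sites. By (a), for every $K'>0$,
\[
e(K')\le\langle H_{\rm loc}\rangle-K'\rho_0+o(1)
\]
as $M\to\infty$. Combining the two bounds,
\[
e(K')\le e(J_0)-(K'-J_0)\rho_0+C\sigma\log(1/\sigma)+o(1).
\]
Let first $M\to\infty$ and then $\sigma\to0$. Every limit point $\rho_*$ of $\rho_0$ satisfies $e(K')\le e(K)-(K'-K)\rho_*$ for all $K'>0$, so $\rho_*=-e'(K)$. Therefore, \emph{in every dimension,}
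\begin{equation}\label{eq:MF}
\lim_{s\to d^+}\ \limsup_{M\to\infty}\ \big|\rho_0-|\psi|^2\big|=0 .
\end{equation}

The thermodynamic limit is taken first. Every point $(\mu,U,K)$ with $c_2<0$ is therefore truly condensed once $s-d$ is small enough, also for $d=1$. Where $c_2\ge0$, the condensate density tends to zero as $s\to d$.

\section{VII. Conclusions}

We have derived an infrared bound for the Bose-Hubbard ground state with power law hopping, valid for $d<s<3d$ at all fillings and couplings, without reflection positivity. For the chain it establishes a condensed phase for every $1<s<3$ and excludes algebraic decay with exponent below $(3-s)/2$. It also shows that the mean-field condensate of Ref.~\cite{FS} becomes exact as $s$ approaches $d$.

We have not located the phase boundary at fixed $s$, nor proved that the condensate vanishes identically inside the lobes. Our bounds also allow a Luttinger liquid with $\gamma\ge(3-s)/2$ at intermediate coupling, as expected near $s=3$ \cite{MGG,Orignac}.

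\end{document}
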